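\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\pred}{\rho_{\mathrm{pred}}}
\newcommand{\est}{\rho_{\mathrm{est}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ovr}{ovr}

\title{The price of linear estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We characterize the symmetric convex constraints under which linear estimators are minimax up to a constant factor, whatever the design of a Gaussian regression.
Under prediction loss, this happens if and only if the constraint's projections have bounded outer volume ratios.
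Under arbitrary quadratic losses, it happens if and only if the constraint's norm has a bounded type~2 constant.
The first result frees the Donoho--Liu--MacGibbon theorem from its coordinate system, at the cost of a universal constant.
We also show that the worst ratio of linear to minimax risk under an $\ell_p$ bound on $m$ linear forms has order $\min\{p,\log m\}$ when $p\ge2$.
For polytopes, this closes a gap left by Javanmard and Zhang.
\end{abstract}

\section{Introduction}

Many statistical procedures are linear in the data.
Ridge regressions, smoothing splines, and truncated series are examples.
Sometimes the best linear procedure is nearly as accurate as any other (Pinsker, 1980).
Sometimes it is far worse (Donoho and Johnstone, 1994).
Which case applies depends on what the analyst knows about the unknown parameter.

For example, suppose she observes each coordinate of a vector with noise.
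If she knows a bound on each coordinate, then linear shrinkage is within $25\%$ of minimax.
If she knows a bound on the sum of their absolute values, then thresholding can beat every linear rule by an unbounded factor.

Donoho, Liu and MacGibbon (1990) explain the difference.
They show that linear rules are within $25\%$ of minimax whenever the constraint set is orthosymmetric and ``quadratically convex.''
But both conditions refer to a coordinate system, and a generic design matrix destroys them.
Later work covers general designs and broader classes of constraints, but loses logarithmic factors (Javanmard and Zhang, 2012; Juditsky and Nemirovski, 2018, 2020).
To our knowledge, the following question has remained open: under exactly which symmetric convex constraints are linear rules minimax up to a constant, for every design?
This paper answers it.

\paragraph{Contributions}

We call the worst ratio of linear to minimax risk the ``price'' of linearity.
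We prove three results about this price.

First, under prediction loss, the price lies between two powers of a volumetric index of the constraint.
The bounds do not involve the dimension.
They imply a universal bound on the price for all linear images of quadratically convex sets, including all zonotopes.

Second, when the loss can be any quadratic form, the price is bounded if and only if the constraint has a bounded type~2 constant.
This condition is strictly stronger than the volumetric one.

Third, we find the order of the worst price among polytopes defined by $m$ linear forms.
Javanmard and Zhang (2012) placed it between $\sqrt{\log m/\log\log m}$ and $\log m$.
We show that it is $\log m$, and we find its order for every $\ell_p$ constraint with $p\ge2$.

\paragraph{Overview}

Section~\ref{sec:example} compares two constraints that linear rules cannot tell apart.
Section~\ref{sec:framework} defines the prices and the geometric indices.
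Section~\ref{sec:prelim} collects bounds on linear and minimax risks.
Sections~\ref{sec:pred}, \ref{sec:est}, and~\ref{sec:poly} state our three theorems.
Section~\ref{sec:lit} compares them with earlier work, and Section~\ref{sec:conclusion} lists what they leave open.
Appendix~\ref{app:facts} states the results we borrow from convex geometry, and Appendix~\ref{app:proofs} gives all proofs.

\section{An illustrative example}
\label{sec:example}

\paragraph{Environment}

An analyst observes $y=\theta+\xi$, where $\xi$ is standard normal in $\R^n$.
She knows either that $\theta$ lies in the cube $[-1,1]^n$ or that it lies in the cross-polytope $\{x:\sum_i|x_i|\le\sqrt n\}$.

\paragraph{Linear rules}

The average risk of a linear rule depends on the prior only through its second moments.
Both sets are inscribed in the sphere of radius $\sqrt n$, and a uniformly random vertex of either has identity covariance.
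As a result, both have linear minimax risk $n/2$.

\paragraph{Nonlinear rules}

The minimax risk is at least $0.4n$ on the cube but at most $\sqrt{2n\log(2n)}$ on the cross-polytope.
Volume accounts for the difference.
The cube has the volume of a ball with radius of order $\sqrt n$, so it has room for many hypotheses that are far apart and hard to distinguish.
The cross-polytope has the volume of a ball with radius of order one.

\paragraph{Other designs}

The cube has central sections that are cross-polytopes of dimension about $\log_2n$.
A design can isolate such a section by measuring all the transverse directions very precisely.
If the loss ignores those directions, then nonlinear rules win even on the cube.
Prediction loss does not ignore them, since it weights each direction by the precision with which it is measured.
This is why our two characterizations differ.

\section{Framework}
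\label{sec:framework}

\subsection{Environment}

\paragraph{Constraint}

The unknown vector $\theta$ lies in a known symmetric convex body $K\subset\R^n$.
That is, $K=-K$ is compact, is convex, and has nonempty interior.
We write $\|\cdot\|$ for the norm with unit ball $K$, $\|\cdot\|_*$ for its dual, $|\cdot|$ for the Euclidean norm, and $|\cdot|_p$ for the $\ell_p$ norm.
The unit ball of $|\cdot|_p$ in $\R^k$ is $\ball_p^k$.
The letters $g$ and $\xi$ denote standard normal vectors.
The letters $c$ and $C$ denote positive universal constants that may change between occurrences.

\paragraph{Data and risks}

The analyst observes $y=A\theta+\xi$ and estimates $B\theta$.
The design $A$ and the target $B$ are known matrices with any numbers of rows.
The minimax risk is
\[
N(K;A,B)\equiv\inf_\delta\sup_{\theta\in K}\E|\delta(y)-B\theta|^2,
\]
where $\delta$ ranges over all measurable rules.
The linear minimax risk $L(K;A,B)$ restricts $\delta$ to be linear.

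For a compact symmetric convex set $S$, we abbreviate $N(S)\equiv N(S;I,I)$ and $L(S)\equiv L(S;I,I)$.
Prediction loss is the case $B=A$, in which the two risks equal $N(AK)$ and $L(AK)$.

\paragraph{Prices}

The prices of linear prediction and linear estimation are
\[
\pred(K)\equiv\sup_{A\ne0}\frac{L(AK)}{N(AK)}
\qquad\text{and}\qquad
\est(K)\equiv\sup_{A,\,B\ne0}\frac{L(K;A,B)}{N(K;A,B)}.
\]
They satisfy $1\le\pred(K)\le\est(K)$.
Both account for every noise level and every invertible noise covariance, because these can be absorbed into $A$.

\subsection{Geometric indices}

\paragraph{Volume}

The outer volume ratio of a symmetric convex body $D\subset\R^k$ is
\[
\ovr(D)\equiv\min\left\{\left(\frac{\vol\mathcal E}{\vol D}\right)^{1/k}:\mathcal E\supseteq D\text{ is a centered ellipsoid}\right\}.
\]
Let $v(K)$ be the supremum of $\ovr(GK)$ over all $k\le n$ and all linear surjections $G:\R^n\to\R^k$.
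This index is small when every projection of $K$ fills much of some ellipsoid.

\paragraph{Type}

The Gaussian type~2 constant $T(K)$ is the least $T$ such that
\[
\E\Big\|\sum_jg_jx_j\Big\|^2\le T^2\sum_j\|x_j\|^2
\]
for all finite sequences $(x_j)$ in $\R^n$.
Both indices are at least one.
Invertible linear maps change neither the indices nor the prices.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Linear risk}

Let $\Q(K)$ be the convex hull of $\{xx^\top:x\in K\}$.
This compact set contains the second moment matrices of all priors on $K$.
For a positive semidefinite matrix $Q$ with square root $U$, define
\[
b(Q)\equiv\tr\left(BU(I+UA^\top AU)^{-1}UB^\top\right).
\]
This is the Bayes risk under the prior $\mathcal N(0,Q)$.
Our first lemma is standard.

\begin{lemma}
\label{lem:dual}
For every compact symmetric convex set $K$, we have $L(K;A,B)=\max_{Q\in\Q(K)}b(Q)$.
Also, $b(tQ)\ge t\,b(Q)$ for $t\in[0,1]$.
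\end{lemma}

Under prediction loss, it is more useful to work with the matrix that maximizes information than with the one that maximizes risk.

\begin{lemma}
\label{lem:dim}
Let $S\ne\{0\}$ be compact, symmetric, and convex.
Let $Q$ maximize $\log\det(I+Q)$ over $\Q(S)$, let $(q_j)$ be its eigenvalues, and define
\[
d\equiv\sum_j\frac{q_j}{1+q_j}.
\]
Let $P$ project orthogonally onto the eigenvectors with $q_j\ge1$.
Then
\begin{enumerate}
\item[(i)] $x^\top(I+Q)^{-1}x\le d$ for all $x\in S$;
\item[(ii)] $P$ has rank at most $2d$, and $|(I-P)x|^2\le2d$ for all $x\in S$;
\item[(iii)] $d\le L(S)\le2d$, and the rule $Py$ has risk at most $4d$ on $S$.
\end{enumerate}
\end{lemma}

So the effective dimension $d$ determines the linear risk up to a factor of two.
Moreover, the best orthogonal projection rule is within a factor of four of the best linear rule.
Our results on prediction therefore apply to truncated series estimators too.

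\subsection{Minimax risk}

The next two lemmas are versions of familiar bounds.

\begin{lemma}
\label{lem:lower}
Let $S\subset\R^m$ be compact, symmetric, and convex, and let $\Gamma:\R^m\to\R^k$ be a linear contraction.
Let $a,r>0$, and suppose $\Gamma(S\cap r\ball_2^m)$ has volume at least $\vol(a\ball_2^k)$.
Then
\[
N(S)\ge\frac{a^2}{12}\min\left\{1,\frac{k}{r^2}\right\}.
\]
\end{lemma}

\begin{lemma}
\label{lem:upper}
Let $S$ be compact, symmetric, and convex.
\begin{enumerate}
\item[(i)] If $x\in S$ and $\hat x$ is the Euclidean projection of $x+\eta$ onto $S$, then $|\hat x-x|^2\le\ip{\eta}{\hat x-x}$.
If $\eta$ is random with mean zero, then $\E|\hat x-x|^2\le\E\max_{z\in S}\ip{\eta}{z}$.
\item[(ii)] If $M$ Euclidean balls of radius $\varepsilon$ cover $S$, then $N(S)\le2\varepsilon^2+8\log M$.
\end{enumerate}
\end{lemma}

\subsection{Comparing the indices}

We also record a known relation between volume and type.

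\begin{lemma}
\label{lem:indices}
We have $T(K)^2=\max_{Q\in\Q(K)}\E\|Q^{1/2}g\|^2$ and $v(K)\le T(K)$.
\end{lemma}

\section{Price of linear prediction}
\label{sec:pred}

Our first theorem shows that the volumetric explanation in Section~\ref{sec:example} holds for every constraint.

\begin{theorem}
\label{thm:pred}
For each $\gamma\in(0,1)$ there is a constant $c_\gamma>0$ such that every symmetric convex body $K$, in every dimension, satisfies
\[
c_\gamma\,v(K)^\gamma\le\pred(K)\le9000\,v(K)^2.
\]
\end{theorem}

Thus a family of constraints has bounded $\pred$ if and only if it has bounded $v$.

The difficulty in the upper bound is localization.
A large projection of $AK$ contains many well-separated points, but their preimages may be so far apart that the data distinguish them easily.
We use Lemma~\ref{lem:dim} to choose a projection of dimension comparable to $d$ that retains every long direction of $AK$.
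We then bound its volume from below and intersect it with a ball of radius $\sqrt{2d}$.
The lengths of the long directions cancel exactly between these two steps.
This is why neither the dimension nor the condition number of $A$ appears in the bound.

A body is orthosymmetric if it is invariant under changing the signs of coordinates.
Such a body is quadratically convex if $\{(x_1^2,\ldots,x_n^2):x\in K\}$ is convex.

\begin{corollary}
\label{cor:dlm}
There is a universal constant $C$ such that $L(AK)\le C\,N(AK)$ for every design $A$ whenever $K$ is
\begin{enumerate}
\item[(i)] orthosymmetric and quadratically convex, or
\item[(ii)] the unit ball of a Schatten $p$-norm with $2\le p\le\infty$.
\end{enumerate}
\end{corollary}

For example, linear prediction is minimax up to a universal constant in every regression with bounded coefficients.
The same holds in every trace regression with a bound on the operator norm.

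\section{Price of linear estimation}
\label{sec:est}

Now let the target $B$ be unrelated to the design.
The relevant index changes from $v$ to $T$.

\begin{theorem}
\label{thm:est}
There is a nondecreasing function $F:[1,\infty)\to[1,\infty)$ such that every symmetric convex body $K\subset\R^n$, for every $n$, satisfies
\begin{enumerate}
\item[(i)] $\est(K)\le24\,T(K)^2$;
\item[(ii)] $T(K)\le F(\est(K))$;
\item[(iii)] $\est(K)\ge c\,T(K)^2/\log^4(en)$.
\end{enumerate}
\end{theorem}

By (i) and (ii), a family of constraints has bounded $\est$ if and only if it has bounded $T$.
By (iii), the bound in (i) is tight for every body, up to a power of the logarithm of the dimension.

The idea behind (i) is that the Gaussian prior in Lemma~\ref{lem:dual} nearly fits inside a multiple $T(K)$ of $K$.
Part (ii) identifies two ways in which type~2 can fail.
Either $K$ has a section that resembles a large cross-polytope, or a suitable linear image of $K$ has unusually small Gaussian width.
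In each case, a weighted least squares rule beats every linear rule on some design.

The cube separates our two theorems.
Its type~2 constant has order $\sqrt{\log n}$, so its price of linear estimation is unbounded.
Its price of linear prediction is bounded by Corollary~\ref{cor:dlm}.

\section{How costly are many restrictions?}
\label{sec:poly}

Finally, suppose the analyst observes $y=\theta+\xi$ and knows an $\ell_p$ bound on $m$ linear forms in $\theta$.
Let $\beta(m,p)$ be the supremum of $L(S)/N(S)$ over all sets
\[
S=\{x\in\R^n:|Gx|_p\le1\}
\]
with $n\le m$ and $G\in\R^{m\times n}$ injective.
The case $p=\infty$ gives all symmetric polytopes with at most $2m$ facets.

\begin{theorem}
\label{thm:poly}
For all $m\ge2$ and $2\le p\le\infty$,
\[
c\min\{p,\log(2m)\}\le\beta(m,p)\le C\min\{p,\log(2m)\}.
\]
The upper bound also holds for $\est(S)$.
\end{theorem}

For fixed finite $p$, adding restrictions cannot push the price above a constant.
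For polytopes, the logarithm in earlier upper bounds is necessary.

The extremal polytopes are defined by matrices of signs, in dimension about $\log^3m$.
They satisfy $v^2\le T^2\le C\log(2m)$ and have price at least $c\log(2m)$.
So the upper bounds in Theorems~\ref{thm:pred} and~\ref{thm:est} are attained, up to universal constants, at arbitrarily large values of $v$ and $T$.

\section{Related literature}
\label{sec:lit}

\paragraph{Orthosymmetric constraints}

Pinsker (1980) shows that linear rules are asymptotically minimax over ellipsoids.
Donoho, Liu and MacGibbon (1990) reduce quadratically convex sets to their hardest rectangular subproblems.
Their constant $1.25$ is much better than ours, but their reduction needs a diagonal design.
Donoho (1994) allows arbitrary designs and convex constraints when the target is a scalar.

\paragraph{General constraints}

Javanmard and Zhang (2012) are closest to Theorems~\ref{thm:pred} and~\ref{thm:poly}.
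They bound the minimax risk from below by volumes of projections of localized sets, as we do in Lemma~\ref{lem:lower}.
They prove that $\beta(m,\infty)$ is $O(\log m)$ and $\Omega(\sqrt{\log m/\log\log m})$, and they conjecture a logarithmic upper bound for finite $p\ge2$.
Ma and Wu (2015) also derive minimax lower bounds from volume ratios.
Our contributions are the choice of projection, the converse, and the extremal polytopes.

Juditsky and Nemirovski (2018, 2020) prove that linear rules are minimax up to logarithmic factors over ``ellitopes'' and ``spectratopes,'' for arbitrary designs and targets.
These classes include the sets in Theorem~\ref{thm:poly}.
Their strategy is to rescale a least favorable Gaussian prior so that it mostly lies in the constraint.
Our proof of Theorem~\ref{thm:est}(i) follows that strategy, combined with the van Trees inequality (Gill and Levit, 1995).
The main novelty in Theorem~\ref{thm:est} is the converse.

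Neykov (2023) characterizes the minimax rate over convex sets by local entropy.
Neykov (2025) uses type~2 and Kolmogorov widths to build estimators that are near-minimax up to polylogarithmic factors.
His estimators, like Juditsky and Nemirovski's, can be computed efficiently under suitable assumptions.
We make no computational claims.

\paragraph{Optimal design and convex geometry}

Lemma~\ref{lem:dim}(i) is a Bayesian version of the equivalence theorem of Kiefer and Wolfowitz (1960).
We extend the resulting subspace by the greedy selection of Dvoretzky and Rogers (1950).
Milman and Pisier (1986) relate bounded volume ratios to weak cotype~2.
In their language, Theorem~\ref{thm:pred} says that $\pred$ is bounded precisely when the dual norms have weak cotype~2 uniformly.

Without noise, comparing linear and nonlinear recovery amounts to extending Hilbert-valued operators from subspaces.
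Maurey (1974) shows that type~2 suffices for such extensions, and Casazza and Nielsen (2003) study whether it is necessary.
Theorem~\ref{thm:est}(ii) proves necessity for the noisy problem.
Its proof uses the noise, so it does not address the noiseless question.

\section{Conclusion}
\label{sec:conclusion}

Linear rules respond to a constraint only through the second moments it permits.
We have identified when this costs no more than a constant factor.
For prediction, the constraint's projections must have large volume.
For general targets, its norm must have type~2.

Two quantitative questions remain.
Theorem~\ref{thm:pred} determines the price of a given body only up to a power.
And the function $F$ in Theorem~\ref{thm:est} comes from Pisier's $K$-convexity theorem; we do not know whether it can be polynomial.

\section*{References}
\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

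Bourgain, J. and Milman, V. (1987). New volume ratio properties for convex symmetric bodies in $\R^n$. \emph{Inventiones Mathematicae}, 88.

Casazza, P. and Nielsen, N. (2003). The Maurey extension property for Banach spaces with the Gordon--Lewis property and related structures. \emph{Studia Mathematica}, 155.

Donoho, D. (1994). Statistical estimation and optimal recovery. \emph{Annals of Statistics}, 22.

Donoho, D. and Johnstone, I. (1994). Minimax risk over $\ell_p$-balls for $\ell_q$-error. \emph{Probability Theory and Related Fields}, 99.

Donoho, D., Liu, R., and MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. \emph{Annals of Statistics}, 18.

Dvoretzky, A. and Rogers, C. (1950). Absolute and unconditional convergence in normed linear spaces. \emph{Proceedings of the National Academy of Sciences}, 36.

Giannopoulos, A. and Hartzoulaki, M. (2002). Random spaces generated by vertices of the cube. \emph{Discrete \& Computational Geometry}, 28.

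Giesy, D. (1966). On a convexity condition in normed linear spaces. \emph{Transactions of the American Mathematical Society}, 125.

Gill, R. and Levit, B. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli}, 1.

Javanmard, A. and Zhang, L. (2012). The minimax risk of truncated series estimators for symmetric convex polytopes. \emph{IEEE International Symposium on Information Theory}.

Juditsky, A. and Nemirovski, A. (2018). Near-optimality of linear recovery in Gaussian observation scheme under $\|\cdot\|_2^2$-loss. \emph{Annals of Statistics}, 46.

Juditsky, A. and Nemirovski, A. (2020). \emph{Statistical Inference via Convex Optimization}. Princeton University Press.

Kiefer, J. and Wolfowitz, J. (1960). The equivalence of two extremum problems. \emph{Canadian Journal of Mathematics}, 12.

Litvak, A., Pajor, A., Rudelson, M., and Tomczak-Jaegermann, N. (2005). Smallest singular value of random matrices and geometry of random polytopes. \emph{Advances in Mathematics}, 195.

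Ma, Z. and Wu, Y. (2015). Volume ratio, sparsity, and minimaxity under unitarily invariant norms. \emph{IEEE Transactions on Information Theory}, 61.

Maurey, B. (1974). Un th\'eor\`eme de prolongement. \emph{Comptes Rendus de l'Acad\'emie des Sciences, S\'erie A}, 279.

Milman, V. and Pisier, G. (1986). Banach spaces with a weak cotype 2 property. \emph{Israel Journal of Mathematics}, 54.

Neykov, M. (2023). On the minimax rate of the Gaussian sequence model under bounded convex constraints. \emph{IEEE Transactions on Information Theory}, 69.

Neykov, M. (2025). Polynomial-time near-optimal estimation over certain type-2 convex bodies. Preprint.

Pajor, A. and Tomczak-Jaegermann, N. (1986). Subspaces of small codimension of finite-dimensional Banach spaces. \emph{Proceedings of the American Mathematical Society}, 97.

Pinsker, M. (1980). Optimal filtering of square-integrable signals in Gaussian noise. \emph{Problems of Information Transmission}, 16.

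Pisier, G. (1982). Holomorphic semi-groups and the geometry of Banach spaces. \emph{Annals of Mathematics}, 115.

Pisier, G. (1989). \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge University Press.

Tomczak-Jaegermann, N. (1974). The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$. \emph{Studia Mathematica}, 50.

\endgroup

\appendix

\section{Additional material}
\label{app:facts}

Our proofs use five published results from convex geometry.
The upper bounds in Theorems~\ref{thm:pred}--\ref{thm:poly} use none of them.

\begin{fact}[Pisier, 1989, Chapter~7]
\label{fact:regular}
For each $\alpha>1/2$ there is $C_\alpha\ge1$ with the following property.
Every symmetric convex body in $\R^k$ has an invertible linear image $D$ such that, for all $t\ge1$, at most $\exp(C_\alpha kt^{-1/\alpha})$ translates of $t\ball_2^k$ cover $D$, and at most that many translates of $tD$ cover $\ball_2^k$.
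\end{fact}

\begin{fact}[Bourgain and Milman, 1987]
\label{fact:bm}
Let $D\subset\R^k$ be a symmetric convex body with polar $D^\circ$.
Then $\vol(D)\vol(D^\circ)\ge c^k\vol(\ball_2^k)^2$.
Moreover, $D$ contains a centered ellipsoid $\mathcal E$ such that $(\vol D/\vol\mathcal E)^{1/k}$ is bounded by a nondecreasing function of the cotype~2 constant of the norm with unit ball $D$.
\end{fact}

Let $\kappa(K)$ be the Gaussian $K$-convexity constant of $\|\cdot\|$, which equals that of $\|\cdot\|_*$.
It is the norm of the projection of vector-valued functions of Gaussian variables onto their linear parts.
In particular, if $f:\R^n\to\R^n$ is square-integrable and $W_0=\E[f(g)g^\top]$, then
\[
\E\|W_0g\|_*^2\le\kappa(K)^2\,\E\|f(g)\|_*^2.
\]

\begin{fact}[Pisier, 1982; Pisier, 1989, Chapter~2]
\label{fact:kconvex}
We have $\kappa(K)\le C\log(en)$.
Moreover, for each integer $k$ there is $\kappa_k<\infty$ such that $\kappa(K)\le\kappa_k$ unless there are $x_1,\ldots,x_k\in K$ with\footnote{Pisier's theorem says that every B-convex space is $K$-convex. The uniform statement follows by applying it to the $\ell_2$-sum of a sequence of spaces in which \eqref{eq:l1} fails. That sum is B-convex (Giesy, 1966).}
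\begin{equation}
\label{eq:l1}
\Big\|\sum_ja_jx_j\Big\|\ge\frac12|a|_1\quad\text{for all }a\in\R^k.
\end{equation}
\end{fact}

\begin{fact}[Pajor and Tomczak-Jaegermann, 1986]
\label{fact:lowM}
Let $S\subset\R^n$ be compact, symmetric, and convex, with Gaussian width $w=\E\max_{z\in S}\ip{g}{z}$.
For each integer $0\le k<n$ there is a subspace $E$ of codimension at most $k$ such that $|z|\le Cw/\sqrt{k+1}$ for all $z\in S\cap E$.
\end{fact}

\begin{fact}[Giannopoulos and Hartzoulaki, 2002; Litvak et al., 2005]
\label{fact:signs}
If $k$ is large enough and $k^2\le m\le2^k$, then there are $m$ vectors in $\{-1,1\}^k$ whose symmetric convex hull contains $c\big(\ball_\infty^k\cap\sqrt{\log m}\,\ball_2^k\big)$.
\end{fact}

\section{Proofs}
\label{app:proofs}

\subsection{Claims in Section~\ref{sec:prelim}}

\subsubsection{Proof of Lemma~\ref{lem:dual}}

Define
\[
R(H,Q)\equiv\tr\left((HA-B)Q(HA-B)^\top\right)+\tr(HH^\top).
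\]
The rule $Hy$ has risk $R(H,\theta\theta^\top)$ at $\theta$, so its maximal risk is $\max_{Q\in\Q(K)}R(H,Q)$.
The function $R$ is continuous, convex in $H$, and affine in $Q$, and $\Q(K)$ is compact and convex.
The minimax theorem therefore gives $L(K;A,B)=\max_Q\min_HR(H,Q)$.

Now $R(H,Q)$ is the average risk of $Hy$ when $\theta=Uz$ with $z$ standard normal.
The posterior mean of $z$ is linear in $y$, and its posterior covariance is $(I+UA^\top AU)^{-1}$.
Hence $\min_HR(H,Q)=b(Q)$.
The last claim follows from $R(H,tQ)\ge tR(H,Q)$.
\qed

\subsubsection{Proof of Lemma~\ref{lem:dim}}

Fix $x\in S$.
The derivative of $\log\det(I+(1-t)Q+txx^\top)$ at $t=0$ equals $x^\top(I+Q)^{-1}x-d$.
It is nonpositive because $Q$ is a maximizer, which proves (i).

Each eigenvalue $q_j\ge1$ contributes at least $1/2$ to $d$, and $(I+Q)^{-1}\succeq(I-P)/2$.
This proves (ii) and the bound on the risk of $Py$.

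Lemma~\ref{lem:dual} gives $L(S)\ge b(Q)=d$.
The rule $Q(I+Q)^{-1}y$ has squared bias $|(I+Q)^{-1}x|^2\le d$ by (i), and variance $\sum_jq_j^2/(1+q_j)^2\le d$.
So $L(S)\le2d$.
\qed

\subsubsection{Proof of Lemma~\ref{lem:lower}}

Let $t\equiv\min\{1,\sqrt k/r\}$ and let $\omega$ be uniform on $\Gamma(S\cap r\ball_2^m)$.
Let $x(\omega)$ be the shortest preimage of $\omega$ in $S$, which is a Borel function of $\omega$.
Take the prior $\theta=t\,x(\omega)$.
It is supported on $S$ and satisfies $|\theta|^2\le k$.
So the mutual information between $\theta$ and $y$ is at most $\E|\theta|^2/2\le k/2$.

Let $h$ denote differential entropy, and suppose a rule $\delta$ has finite average risk $R$.
Since $t\omega=\Gamma\theta$ and $\Gamma$ is a contraction, we have $\E|t\omega-\Gamma\delta(y)|^2\le R$.
Gaussians maximize entropy for a given second moment, so
\[
h(t\omega)-\frac k2\le h(t\omega\mid y)\le\frac k2\log\frac{2\pi eR}{k}.
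\]
The ball $\ball_2^k$ contains a cube of side $2/\sqrt k$, so $h(t\omega)\ge k\log(2ta/\sqrt k)$.
Rearranging gives $R\ge2t^2a^2/(\pi e^2)\ge t^2a^2/12$.
\qed

\subsubsection{Proof of Lemma~\ref{lem:upper}}

The projection satisfies $\ip{x+\eta-\hat x}{x-\hat x}\le0$, which is the first claim in (i).
The second follows because $\E\ip{\eta}{x}=0$.

For (ii), let $\hat x$ be the center nearest to $y=x+\xi$, and let $x_0$ be a center within $\varepsilon$ of $x$.
Expanding $|y-\hat x|^2\le|y-x_0|^2$ and taking expectations gives
\[
\frac12\E|\hat x-x|^2\le\varepsilon^2+\E\max_z\left(2\ip{\xi}{z-x}-\frac12|z-x|^2\right),
\]
where $z$ ranges over the centers.
Each term $X_z$ inside the maximum satisfies $\E e^{X_z/4}=1$.
By Jensen's inequality, the expected maximum is at most $4\log M$.
\qed

\subsubsection{Proof of Lemma~\ref{lem:indices}}

The set $\Q(K)$ consists of the finite sums $Q=\sum_jx_jx_j^\top$ with $\sum_j\|x_j\|^2\le1$.
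The vectors $Q^{1/2}g$ and $\sum_jg_jx_j$ have the same law, which proves the first claim.

Let $D=GK\subset\R^k$ with $G$ surjective, and let $\|\cdot\|_D$ be its norm.
Lifting vectors to preimages of equal norm shows that $T(D)\le T(K)$.
Choose coordinates in which $\ball_2^k$ is the ellipsoid of least volume containing $D$.
John's theorem gives $I/k\in\Q(D)$, so $\E\|g\|_D^2\le kT(K)^2$.
Thus $\E\|u\|_D^2\le T(K)^2$ when $u$ is uniform on the unit sphere.
Integration in polar coordinates and Jensen's inequality give
\[
\frac{\vol D}{\vol\ball_2^k}=\E\|u\|_D^{-k}\ge T(K)^{-k}.
\]
Hence $\ovr(D)\le T(K)$.
\qed

\subsection{Claims in Sections~\ref{sec:pred}--\ref{sec:poly}}

\subsubsection{Proof of Theorem~\ref{thm:pred}: upper bound}

Fix $A\ne0$, and write $S\equiv AK$ and $v\equiv v(K)$.
Take $Q$, $d$, and $P$ from Lemma~\ref{lem:dim}.

Suppose first that $d\le2$.
Some $x\in S$ has $|x|^2\ge\tr Q\ge d$.
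Apply Lemma~\ref{lem:lower} with $k=1$, $\Gamma=\ip{x/|x|}{\cdot}$, and $a=r=\sqrt d$.
This gives $N(S)\ge\min\{d,1\}/12\ge L(S)/48$.
So we may assume $d>2$.

\paragraph{Step 1: Choosing a projection}

Let $E_1$ be the range of $P$, let $k_1$ be its dimension, and let $Q_1\succeq I$ be the restriction of $Q$ to $E_1$.
Define
\[
\tau\equiv\sum_{j:q_j<1}q_j,\qquad k_2\equiv\lfloor\tau\rfloor,\qquad k\equiv k_1+k_2.
\]
The sum $k_1+\tau=\sum_j\min\{1,q_j\}$ lies in $[d,2d]$.
Since $d>2$, it follows that
\begin{equation}
\label{eq:k}
d/2<k\le2d.
\end{equation}

We choose $x_1,\ldots,x_{k_2}\in S$ in turn.
At step $j$, let $\Pi_j$ project onto the orthogonal complement of $E_1+\operatorname{span}\{x_1,\ldots,x_{j-1}\}$.
On $E_1^\perp$, the matrix $Q$ has trace $\tau$ and eigenvalues below one.
So $\tr(\Pi_jQ)\ge\tau-(j-1)$.
Because $Q$ is an average of matrices $xx^\top$ with $x\in S$, we can pick $x_j\in S$ with
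\begin{equation}
\label{eq:greedy}
|\Pi_jx_j|^2\ge k_2-j+1.
\end{equation}

Let $E\equiv E_1+\operatorname{span}\{x_1,\ldots,x_{k_2}\}$, which has dimension $k$.
Let $E_2$ be the orthogonal complement of $E_1$ in $E$, and write $z=(z_1,z_2)$ for the corresponding components of $z\in E$.
Let $\Gamma$ project orthogonally onto $E$, and set $D\equiv\Gamma S$.

The set $D$ spans $E$.
Indeed, if $u\in E$ is orthogonal to $D$, then $u^\top Qu=0$, and so $Pu=0$.
But $u$ is also orthogonal to each $x_j$, so $u=0$.
Thus $D$ is a symmetric convex body in $E$ and a linear image of $K$.

\paragraph{Step 2: Bounding its volume}

By the definition of $v$, there is a positive definite operator $M$ on $E$ such that $z^\top Mz\le1$ on $D$ and
\[
\vol D\ge v^{-k}(\det M)^{-1/2}\vol\ball_2^k.
\]
Let $M_1$ be the $E_1$ block of $M$ and let $M_2$ be its Schur complement, so that $\det M=\det M_1\det M_2$.
Determinants of empty blocks equal one.

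Averaging the inequality $z^\top Mz\le1$ gives $\tr(M\Gamma Q\Gamma)\le1$.
Since $E_1$ is invariant under $Q$, we have $\Gamma Q\Gamma\succeq Q_1\oplus0$.
Hence $\tr(M_1Q_1)\le1$, and the AM--GM inequality gives
\[
\det M_1\det Q_1\le\frac1{k_1!}.
\]

Next, let $Z$ be the square matrix whose columns are the $E_2$ components of $x_1,\ldots,x_{k_2}$ in an orthonormal basis.
Gram--Schmidt orthogonalization and \eqref{eq:greedy} give $(\det Z)^2\ge k_2!$.
Each $x_j$ lies in $D$, and $z_2^\top M_2z_2\le z^\top Mz$ for all $z\in E$.
So the diagonal entries of $Z^\top M_2Z$ are at most one.
Hadamard's inequality then gives $\det M_2\le1/k_2!$.

Finally, $k_1!\,k_2!\ge k!/2^k\ge(k/(2e))^k$.
Therefore
\begin{equation}
\label{eq:volD}
\vol D\ge\sqrt{\det Q_1}\left(\frac{k}{2ev^2}\right)^{k/2}\vol\ball_2^k.
\end{equation}

\paragraph{Step 3: Localizing}

Define
\[
\mathcal B\equiv\{z\in E:|z|^2\le2d\}
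\qquad\text{and}\qquad
\mathcal E\equiv\{z\in E:z_1^\top Q_1^{-1}z_1+|z_2|^2\le2d\}.
\]
Then $\mathcal B\subseteq\mathcal E$ and $\vol\mathcal E=\sqrt{\det Q_1}\,\vol\mathcal B$.
We have $(I+Q)^{-1}\succeq\frac12(Q_1^{-1}\oplus I)$, so Lemma~\ref{lem:dim}(i) gives $D\subseteq\mathcal E$ too.

The function $z\mapsto\vol(D\cap(\mathcal B+z))$ is even and log-concave, so it is largest at zero.
It vanishes outside $D+\mathcal B\subseteq2\mathcal E$ and has integral $\vol D\cdot\vol\mathcal B$.
Combining these facts with \eqref{eq:volD} yields
\[
\vol(D\cap\mathcal B)\ge\frac{\vol D\cdot\vol\mathcal B}{2^k\vol\mathcal E}\ge\left(\frac{k}{8ev^2}\right)^{k/2}\vol\ball_2^k.
\]

\paragraph{Step 4: Bounding the risk}

If $x\in S$ and $\Gamma x\in\mathcal B$, then $|Px|^2\le2d$.
Also $|(I-P)x|^2\le2d$ by Lemma~\ref{lem:dim}(ii), so $|x|^2\le4d$.
Thus Lemma~\ref{lem:lower} applies with $a^2=k/(8ev^2)$ and $r^2=4d$.
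By \eqref{eq:k} and Lemma~\ref{lem:dim}(iii),
\[
N(S)\ge\frac1{12}\cdot\frac{k}{8ev^2}\cdot\frac{k}{4d}\ge\frac{d}{1536\,ev^2}\ge\frac{L(S)}{3072\,ev^2}.
\]
Since $3072\,e<9000$, the bound follows.
\qed

\subsubsection{Proof of Theorem~\ref{thm:pred}: lower bound}

Let $\rho\equiv\pred(K)$ and $\alpha\equiv1/\gamma-1/2>1/2$.
Let $D\subset\R^k$ be a full-dimensional linear image of $K$.
Outer volume ratios are invariant under invertible linear maps, so we may assume $D$ has the covering properties in Fact~\ref{fact:regular}.
Taking $t=1$ there gives $\vol D\ge e^{-C_\alpha k}\vol\ball_2^k$.
We construct a small ellipsoid containing $D$.

Fix an integer $i\ge1$, and define $j,t,s>0$ by
\[
j\equiv k2^{-i},\qquad t\equiv(32C_\alpha\rho\,2^i)^\alpha,\qquad s^2\equiv\frac{j}{8\rho t^2}.
\]
At most $\exp(j/(32\rho))$ balls of radius $st$ cover $sD$.
So Lemma~\ref{lem:upper}(ii) gives $N(sD)\le j/(2\rho)$, and hence $L(sD)\le j/2$.
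By Lemma~\ref{lem:dim}, there is an orthogonal projection $P_i$ of rank at most $k2^{-i}$ such that, for all $x\in D$,
\[
|(I-P_i)x|^2\le\frac{j}{s^2}=R^2\,4^{\alpha i},
\qquad\text{where}\quad R^2\equiv8\rho(32C_\alpha\rho)^{2\alpha}.
\]
Therefore the matrix
\[
M\equiv R^{-2}\sum_{i\ge1}2^{-(1+2\alpha)i}(I-P_i)
\]
satisfies $x^\top Mx\le1$ on $D$.

Let $\mu_1\le\cdots\le\mu_k$ be the eigenvalues of $M$.
Given $l\le k$, let $i\ge1$ be the least integer with $2^i>k/l$.
Then $P_i$ has rank less than $l$, and $2^i\le2k/l$.
The Courant--Fischer theorem gives $\mu_l\ge R^{-2}(l/(2k))^{1+2\alpha}$.
Multiplying over $l$ and using $k!\ge(k/e)^k$ shows that $(\det M)^{1/k}\ge R^{-2}(2e)^{-(1+2\alpha)}$.
Hence
\[
\ovr(D)\le e^{C_\alpha}(2e)^{\alpha+1/2}R.
\]
The right side equals $\rho^{\alpha+1/2}=\rho^{1/\gamma}$ times a constant that depends only on $\gamma$.
Taking the supremum over $D$ completes the proof.
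\qed

\subsubsection{Proof of Corollary~\ref{cor:dlm}}

In case (i), the norm $\|\cdot\|$ is a 2-convex lattice norm with constant one.
Its dual is 2-concave with constant one, so Khintchine's inequality bounds the dual's cotype~2 constant universally.
In case (ii), the dual is a Schatten norm with exponent in $[1,2]$.
These norms also have universally bounded cotype~2 constants (Tomczak-Jaegermann, 1974).

Let $D=GK\subset\R^k$ with $G$ surjective.
Then $D^\circ$ is the unit ball of $u\mapsto\|G^\top u\|_*$, which inherits the cotype bound.
By Fact~\ref{fact:bm}, there is a centered ellipsoid $\mathcal E\subseteq D^\circ$ with $\vol D^\circ\le C^k\vol\mathcal E$.
Then $D\subseteq\mathcal E^\circ$ and
\[
\frac{\vol\mathcal E^\circ}{\vol D}=\frac{\vol(\ball_2^k)^2}{\vol\mathcal E\cdot\vol D}\le c^{-k}\frac{\vol D^\circ}{\vol\mathcal E}\le(C/c)^k.
\]
So $v(K)$ is universally bounded, and Theorem~\ref{thm:pred} applies.
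\qed

\subsubsection{Proof of Theorem~\ref{thm:est}(i)}

Fix $A$ and $B$, and write $T\equiv T(K)$.
Let $Q$ attain the maximum in Lemma~\ref{lem:dual}, and let $U\equiv Q^{1/2}$.
If $\|u\|_*\le1$, then $|Uu|^2=u^\top Qu\le1$.
So $z\mapsto\|Uz\|$ is 1-Lipschitz for the Euclidean norm.
Also $\E\|Ug\|\le T$ by Lemma~\ref{lem:indices}.
Therefore
\[
\chi(z)\equiv\max\{0,\,T+\sqrt2-\|Uz\|\}
\]
is 1-Lipschitz and satisfies $\E\chi(g)^2\ge(\E\chi(g))^2\ge2$.

Let $z$ have density proportional to $\chi(z)^2e^{-|z|^2/2}$, and let $V\equiv U/(T+\sqrt2)$.
Then $\theta=Vz$ is a prior on $K$.
The negative of the score of $z$ is $s_0\equiv z-2\nabla\chi(z)/\chi(z)$.
For a unit vector $u$, Gaussian integration by parts gives
\[
\E\big[\ip ug\,\partial_u(\chi^2)(g)\big]=\E\big[(\ip ug^2-1)\chi(g)^2\big].
\]
Since $\nabla\chi=0$ almost everywhere on $\{\chi=0\}$, it follows that
\[
\E\ip{u}{s_0}^2
=\frac{\E\big(\ip ug\chi(g)-2\partial_u\chi(g)\big)^2}{\E\chi(g)^2}
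=2-\E\ip uz^2+\frac{4\,\E(\partial_u\chi(g))^2}{\E\chi(g)^2}\le4.
\]

Now let $s\equiv s_0-VA^\top\xi$.
This is minus the gradient in $z$ of the log joint density of $(z,y)$.
That density is Lipschitz in $z$ and has Gaussian decay, so integration by parts gives $\E[s\mid y]=0$ and $\E[zs^\top]=I$.
Independence of $z$ and $\xi$ gives
\[
\E[ss^\top]\preceq J\equiv4I+VA^\top AV.
\]

Let $\delta$ be a rule with finite average risk and error $\Delta\equiv BVz-\delta(y)$.
Then $\E[\Delta s^\top]=BV$.
Expanding $\E|\Delta-BVJ^{-1}s|^2\ge0$ yields
\[
\E|\Delta|^2\ge\tr(BVJ^{-1}VB^\top)=b\left(\frac{Q}{4(T+\sqrt2)^2}\right)\ge\frac{L(K;A,B)}{4(T+\sqrt2)^2},
\]
where the last step uses Lemma~\ref{lem:dual}.
Finally, $4(T+\sqrt2)^2\le24T^2$ because $T\ge1$.
\qed

\subsubsection{Proof of Theorem~\ref{thm:est}(ii) and (iii)}

Write $\rho\equiv\est(K)$ and $\kappa\equiv\kappa(K)$.
We use two lemmas.

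\begin{lemma}
\label{lem:width}
We have $T(K)\le2\kappa\rho$ and $T(K)\le C\kappa\sqrt\rho\,\log(en)$.
\end{lemma}

\begin{proof}
Invertible matrices are dense in $\Q(K)$.
So, by Lemma~\ref{lem:indices}, it suffices to bound $\ell\equiv(\E\|Q^{1/2}g\|^2)^{1/2}$ for each invertible $Q\in\Q(K)$.
After a linear change of coordinates, we may assume $Q=I$.

Let $f$ be the gradient of $\frac12\|\cdot\|^2$, which exists almost everywhere.
Then $\|f(g)\|_*=\|g\|$ and $\ip{f(g)}{g}=\|g\|^2$.
Set $W_0\equiv\E[f(g)g^\top]$ and $W\equiv(W_0W_0^\top)^{1/2}$.
The vectors $Wg$ and $W_0g$ have the same law, so
\begin{equation}
\label{eq:W}
\tr W\ge\tr W_0=\ell^2
\qquad\text{and}\qquad
\E\|Wg\|_*\le\kappa\ell.
\end{equation}

For the first bound, take $A=I$ and $B=W^{1/2}$.
Lemma~\ref{lem:dual} gives $L(K;A,B)\ge b(I)=\frac12\tr W$.
By Lemma~\ref{lem:upper}(i), projecting $By$ onto $BK$ has risk at most $\E\|W\xi\|_*$.
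So \eqref{eq:W} gives $\ell^2/2\le\rho\kappa\ell$.

For the second bound, let $w_1\ge\cdots\ge w_n$ be the eigenvalues of $W$, and fix $0\le k<n$.
The set $WK$ has Gaussian width at most $\kappa\ell$.
Let $E$ be the subspace that Fact~\ref{fact:lowM} provides for this set, and let $\Pi$ project orthogonally onto $E^\perp$.
Take $B=W$ and $A=t\Pi W$ with $t>0$.
The matrix $(I+A^\top A)^{-1}$ dominates the projection onto the kernel of $A$, which has codimension at most $k$.
Hence
\[
L(K;A,B)\ge b(I)\ge\sum_{j>k}w_j^2.
\]

Let $\hat\theta$ be a measurable minimizer of $|y-Ax|$ over $x\in K$.
Lemma~\ref{lem:upper}(i) gives $|A(\hat\theta-\theta)|\le|\xi|$.
So the rule $W\hat\theta$ shows that
\[
N(K;A,B)\le\E\max\{|z|^2:z\in2WK,\ |\Pi z|\le|\xi|/t\}.
\]
As $t\to\infty$, compactness and bounded convergence show that the right side tends to the maximum of $|z|^2$ over $2WK\cap E$.
Therefore
\[
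\sum_{j>k}w_j^2\le\frac{C\rho\kappa^2\ell^2}{k+1}.
\]
Taking $k=\lfloor j/2\rfloor$ gives $w_j\le C\sqrt\rho\,\kappa\ell/j$ for each $j$.
Summing over $j$ and using \eqref{eq:W} gives $\ell^2\le C\sqrt\rho\,\kappa\ell\log(en)$.
\end{proof}

\begin{lemma}
\label{lem:section}
If $x_1,\ldots,x_k\in K$ satisfy \eqref{eq:l1}, then $k\le128\rho^2\log(2k)$.
\end{lemma}

\begin{proof}
The $x_j$ are linearly independent, so we may assume they are the first $k$ standard basis vectors.
Split vectors into their first $k$ and last $n-k$ coordinates, indicated by subscripts $1$ and $2$.
Take $B\theta=\theta_1$ and $A\theta=(\sqrt k\,\theta_1,t\theta_2)$ with $t>0$.
Lemma~\ref{lem:dual}, with $Q=\frac1k\sum_jx_jx_j^\top$, gives $L(K;A,B)\ge1/2$.

Define $G\theta\equiv(\theta_1,\sqrt t\,\theta_2)$.
Rescaling the data produces $G\theta+(\xi_1/\sqrt k,\xi_2/\sqrt t)$.
Let $G\hat\theta$ be the projection of this vector onto $GK$.
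Lemma~\ref{lem:upper}(i) gives
\[
|\hat\theta_1-\theta_1|^2\le\max_{\Delta\in2K}\left(\frac{\ip{\xi_1}{\Delta_1}}{\sqrt k}+\ip{\xi_2}{\Delta_2}-t|\Delta_2|^2\right).
\]
The right side is integrable and does not depend on $\theta$.
As $t\to\infty$, it decreases to the maximum over $\Delta\in2K$ with $\Delta_2=0$.
Such $\Delta$ satisfy $|\Delta_1|_1\le4$ by \eqref{eq:l1}.
Hence
\[
\limsup_{t\to\infty}N(K;A,B)\le\frac{4\,\E|\xi_1|_\infty}{\sqrt k}\le4\sqrt{\frac{2\log(2k)}{k}}.
\]
Comparing this with $L(K;A,B)\ge1/2$ proves the claim.
\end{proof}

Let $k(\rho)$ be the least positive integer with $k>128\rho^2\log(2k)$.
Lemma~\ref{lem:section} and Fact~\ref{fact:kconvex} give $\kappa\le\kappa_{k(\rho)}$.
So Lemma~\ref{lem:width} proves (ii) with $F(\rho)\equiv2\rho\max\{1,\kappa_1,\ldots,\kappa_{k(\rho)}\}$.
Part (iii) follows from the second bound in Lemma~\ref{lem:width} and the bound $\kappa\le C\log(en)$.
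\qed

\subsubsection{Proof of Theorem~\ref{thm:poly}}

\paragraph{Upper bound}

Let $2\le q<\infty$ and $x_j\in\R^m$.
A standard normal variable has $q$th absolute moment at most $q^{q/2}$.
So Jensen's and Minkowski's inequalities give
\[
\E\Big|\sum_jg_jx_j\Big|_q^2\le q\Big(\sum_{i=1}^m\Big(\sum_jx_{ji}^2\Big)^{q/2}\Big)^{2/q}\le q\sum_j|x_j|_q^2.
\]
Take $q=\min\{p,2\log(2m)\}$, which is at least two.
Then $|x|_p\le|x|_q\le e|x|_p$ on $\R^m$.
Hence $T(S)^2\le e^2q$ for every set $S$ in the definition of $\beta(m,p)$.
Theorem~\ref{thm:est}(i) now gives the bound.

\paragraph{Lower bound}

Let $m'\equiv\lfloor\min\{m,e^p\}\rfloor$, $t\equiv\log m'$, and $k\equiv\lceil t^3\rceil$.
Then $t\ge c\min\{p,\log(2m)\}$, so it suffices to show that $\beta(m,p)\ge ct$.
Since $\beta(m,p)\ge1$, we may assume $t$ exceeds a large universal constant.
Then $k^2\le m'\le2^k$.

Let the rows of $G\in\R^{m\times k}$ be the $m'$ sign vectors from Fact~\ref{fact:signs}, followed by zero rows.
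Define
\[
S\equiv\{x\in\R^k:|Gx|_p\le e\sqrt k\}.
\]
Each column of $G$ has $\ell_p$ norm $(m')^{1/p}\le e$.
So $S$ contains $\sqrt k$ times each standard basis vector, and $I\in\Q(S)$.
Lemma~\ref{lem:dual} gives $L(S)\ge k/2$.

On the other hand, $|Gx|_\infty\le e\sqrt k$ on $S$.
Taking polars in Fact~\ref{fact:signs} therefore gives
\[
S\subseteq C\sqrt k\,\ball_1^k+C\sqrt{k/t}\,\ball_2^k.
\]
In particular, $G$ is injective.
Write $\theta=\theta'+\theta''$ according to this sum, and let $\delta$ be the Euclidean projection onto $C\sqrt k\,\ball_1^k$.
Projections onto convex sets are 1-Lipschitz, so
\[
|\delta(\theta+\xi)-\theta|\le|\delta(\theta'+\xi)-\theta'|+2|\theta''|.
\]
Lemma~\ref{lem:upper}(i) now gives
\[
N(S)\le C\sqrt{k\log(2k)}+\frac{Ck}{t}\le\frac{Ck}{t},
\]
where the last step uses $k=\lceil t^3\rceil$.
Hence $L(S)/N(S)\ge ct$.
\qed

\end{document}
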